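# Chirally cosmetic surgeries of opposite signs have opposite slopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset S^3$ be a nontrivial knot. We prove that if $S^3_r(K)\cong -S^3_{r'}(K)$ and $rr'<0$, then $r'=-r$. This was conjectured by Ichihara, Ito and Saito. Consequently, two distinct rational surgeries on $K$ can be homeomorphic only if their slopes are opposite or they are L-spaces.

## 1. Introduction

We write $\cong$ for orientation-preserving homeomorphism and $\overline K$ for the mirror of $K$. Distinct rational slopes $r,r'$ are *chirally cosmetic* if $S^3_r(K)\cong -S^3_{r'}(K)$. Ichihara, Ito and Saito [IIS2, Conjecture 2] conjectured the following for nontrivial knots.

1. Pairs with $r'=-r$ occur only for amphichiral knots.
2. Pairs with $rr'>0$ occur only for the torus knots $T(2,n)$.
3. Pairs with $rr'<0$ and $r'\ne -r$ never occur.

Ren [Ren] recently disproved part 1. Part 3 was known in the following cases, among others.

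- Knots with $\nu(K)=\nu(\overline K)=0$, slopes with numerator at most 2, and knots satisfying various inequalities among finite type invariants [IIS2].
- Alternating knots of genus one [IIS1].
- L-space knots, alternating odd pretzel knots and many Whitehead doubles [V].
- Positive two-bridge knots [I2], and special alternating knots with more than 63 twist regions [I1].
- Hyperbolic knots with at most 15 crossings [FPS].

To my knowledge it was open even for alternating knots. We prove it for all knots.

**Theorem 1.** *Let $K\subset S^3$ be nontrivial. If $S^3_r(K)\cong -S^3_{r'}(K)$ and $rr'<0$, then $r'=-r$.*

**Corollary 2.** *Let $K$ be nontrivial. Let $r\neq r'$ be rational slopes for which $S^3_r(K)$ and $S^3_{r'}(K)$ are homeomorphic as unoriented manifolds.*

*(a) Either $r'=-r$ and $\tau(K)=0$, or $rr'>0$ and both surgeries are L-spaces.*

*(b) If $K$ is alternating and is not a $T(2,n)$, then $r'=-r$ and $K$ has signature zero.*

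In particular, no nontrivial special alternating knot other than $T(2,n)$ has chirally cosmetic surgeries. Part 2 of the conjecture is not settled here, nor is the case $r'=-r$ for alternating knots of signature zero.

**Method.** Ichihara and Jong [IJ] study purely cosmetic surgeries in two steps. Heegaard Floer homology confines a counterexample to a few explicit families, and finite type invariants are then evaluated on those families. Our proof has a similar outline, with families of surgery parameters in place of families of diagrams.

The mod 2 grading forces the Conway coefficient $a_2(K)$ to be at least 2. The correction terms give an identity in a cyclic group ring, and a descent reduces its solutions to an explicit list. Evaluating the Casson–Walker invariant on the list gives $a_2(K)\le1$, with one exception that is easily excluded. Denominators at most 4 are treated separately.

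Combining Floer homology with the Casson–Walker invariant follows Ni and Wu [NW]. That invariant was applied to chirally cosmetic surgeries in [IIS1]. The group ring identity is modelled on the classical Reidemeister torsion argument for lens space surgeries.

**Dedekind sums.** For coprime $a,b$ with $b>0$, put $S(a,b)=12s(a,b)$. This depends only on $a \bmod b$, is odd in $a$, and is unchanged when $a$ is inverted mod $b$. It satisfies $|S(a,b)|\le b-3+2/b$. For pairwise coprime positive integers, Rademacher's reciprocity law [Ra] is
$$S(ab^{-1},c)+S(bc^{-1},a)+S(ca^{-1},b)=\frac{a^2+b^2+c^2}{abc}-3. \tag{1}$$
The case $c=1$ is ordinary reciprocity.

**Setup.** Suppose Theorem 1 fails. After mirroring $K$ if necessary,
$$Y=S^3_{p/q}(K)\cong -S^3_{-p/q'}(K)\cong S^3_{p/q'}(\overline K),\qquad p>0,\quad q>q'>0, \tag{2}$$
with $p$ coprime to $qq'$. Fix $q,q'$ and put $k=q-q'$. For any positive $p$ coprime to $qq'$, define
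$$G(p)=\frac{p\,\bigl(S(q,p)-S(q',p)\bigr)}{24k}.$$

## 2. A lower bound from Floer homology

We use $\mathbb F_2$ coefficients and the following known results.

**(F1)** ([OS2, Proposition 9.6]; see [V] for this form.) With $\hat\nu=2\tau(K)-\epsilon(K)$, there is an integer $r_0\ge0$ such that for all nonzero slopes
$$\dim\widehat{HF}(S^3_{a/b}(K))=|a-b\hat\nu|+|b|r_0 .$$
For nontrivial $K$ we have $(\hat\nu,r_0)\neq(0,0)$, since an L-space slope has absolute value at least $2g(K)-1$.

**(F2)** ([OS2]; see [NW, §2].) For $a,b>0$, the group $HF^+(S^3_{\pm a/b}(K))$ is the homology of the cone of a map $\mathbb A\to\mathbb B$. Here $\mathbb A$ contains $b$ copies of each complex $A_s^+$, and $\mathbb B$ is a sum of copies of $CF^+(S^3)$. The cone can be truncated to finitely many terms, discarding only terms whose homology is a tower. For positive slopes the induced map $D$ on homology is onto. For negative slopes the truncated $\mathbb B$ has one more tower than the truncated $\mathbb A$ in each Spin$^c$ structure.

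**(F3)** ([BL], [OS1]; see [NW, §3].) The Casson–Walker invariant satisfies
$$\lambda(S^3_{a/b}(K))=\frac ba\,a_2(K)-\frac{S(b,a)}{24}\qquad(a>0).$$
For an integer homology sphere, $\lambda=\chi(HF_{\rm red})-d/2$. Also $d(S^3_{1/b}(K))\le0$ for $b>0$.

**Proposition 3.** *If (2) holds, then $\hat\nu\ge1$, and there is an integer $N$ with*
$$kN=\min(p,q\hat\nu),\qquad 2\le N\le a_2(K)=G(p).$$

*Proof.* Since $a_2(\overline K)=a_2(K)$, (F3) gives $a_2(K)=G(p)$. By (F1),
$$|p-q\hat\nu|+qr_0=|p+q'\hat\nu|+q'r_0 .$$
If $\hat\nu\le0$, the left side is strictly larger. So $\hat\nu\ge1$, and the equation becomes $kN=\min(p,q\hat\nu)$ with $N=(r_0+\hat\nu)/2$. This is an integer because $\dim\widehat{HF}(S^3_1(K))=2N-1$ is odd.

Normalize mod 2 gradings so that towers are even. Let $o$ be the dimension of the odd part of $\bigoplus_sH_*(A_s^+)$. The map $D$ kills this odd part.

For a positive slope $a/b$ we have $HF^+=\ker D$. So the odd part of $HF_{\rm red}$ has dimension $bo$.

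For the slope $-a/b$, the submodule $\operatorname{coker}D$ is nonzero and $U$-divisible in each Spin$^c$ structure, so it is the tower. Thus $HF_{\rm red}=\ker D$, with parity reversed by the cone. So the even part of $HF_{\rm red}$ has dimension $bo$.

Reversing the orientation of a rational homology sphere interchanges the even and odd parts of $HF_{\rm red}$. Hence (2) gives $qo=q'o$, and $o=0$.

It follows that $HF_{\rm red}(S^3_{1/2}(K))$ is even, so its dimension is at most $2a_2(K)$ by (F3). Since $\dim\widehat{HF}\le1+2\dim HF_{\rm red}$, we get $4N-1\le1+4a_2(K)$. Thus $N\le a_2(K)$.

Finally, if $N=1$ then $k=p$, because $k<q$. Then $q\equiv q'\pmod p$ and $G(p)=0$, a contradiction. ∎

**Proposition 4.** *If (2) holds, then $q'\ge5$.*

*Proof.* Suppose $q'\le4$. Then $S(p,q')\le3/2$, and $k/p\le1/2$ by Proposition 3. Applying reciprocity to the inequality $G(p)\ge N$ gives
$$\frac{24kN}{p}+\frac{pk}{qq'}<2-S(p,q)\le k+3.4 . \tag{3}$$

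Suppose $kN=q\hat\nu$. Then $k(N-\hat\nu)=q'\hat\nu$, so $k\le4\hat\nu$. By the AM–GM inequality, the left side of (3) is at least
$$2\sqrt{6k\hat\nu}\ge\max(\sqrt{24k},\sqrt6\,k)>k+3.4,$$
a contradiction.

So $kN=p$. Then (3) gives $k\ge21$ and $Nk^2<4(k+4)(k-20)$, whence $N\le3$. Put $B=Nq'\in[2,12]$. Since $p\equiv-B\pmod q$, reciprocity gives
$$-S(p,q)=S(B,q)<\frac qB+8<\frac{pk}{qq'}+8,$$
where the last step uses $q<2k$. Now (3) gives $24<10$. ∎

**From now on $q>q'\ge5$.**

## 3. Correction terms

Call $P\in\mathbb Z[t^{\pm1}]$ *$(p,q)$-small* if $P(t)=P(t^{-1})$, $P(1)=1$, and its top degree $g$ satisfies $q(2g-1)<p$.

Let $p,\ell\ge1$ satisfy $\ell^2qq'\equiv1\pmod p$. In $\mathbb Z[\mu]/(\mu^p-1)$ put
$$x'=\mu^\ell,\qquad \mu'=x'^{\,q'},\qquad x=\mu'^{\,\ell},\qquad\text{so that }\mu=x^q .$$
Call $(p,\ell)$ *admissible* if there are a $(p,q)$-small $P$, a $(p,q')$-small $P'$ and an integer $h$ with
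$$P(\mu)(1+\mu+\dots+\mu^{\ell-1})=\mu^hP'(\mu')(1+\mu'+\dots+\mu'^{\,\ell-1}). \tag{4}$$
Equivalently, at every $p$-th root of unity $\mu\ne1$,
$$\frac{P(\mu)}{(1-\mu)(1-x)}=\frac{\mu^hP'(\mu')}{(1-\mu')(1-x')}.$$
This form shows that admissibility depends only on $\pm\ell \bmod p$.

We write $T_s(t)=t^s-t^{s-1}-t^{1-s}+t^{-s}$.

**Proposition 5.** *If (2) holds, then $(p,\ell)$ is admissible for some $\ell$.*

*Proof.* We have $p\ge2$ by Proposition 3. Use the affine identification of $\mathrm{Spin}^c(Y)$ with $\mathbb Z/p$ from [OS2]. By [NW, Proposition 1.6], for $0\le i<p$,
$$d(Y,i)=d_0(i)-2W(i),\qquad W(i)=\max\{V_{\lfloor i/q\rfloor},V_{\lfloor(p+q-1-i)/q\rfloor}\}.$$
Here $V_0\ge V_1\ge\cdots$ are integers that are eventually zero, and $d_0$ denotes the correction terms of $p/q$ surgery on the unknot. The lens space recursion [OS1, Proposition 4.8] gives
$$d_0(i+q)-d_0(i)=(2i+1-p)/p\qquad(0\le i<p).$$

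Work in $\mathbb Q[x]/(x^p-1)$, and put $\mu=x^q$ and $\Sigma=\sum_ix^i$. The last formula gives
$$(1-x)(1-\mu)\sum_i d_0(i)x^i=-2\mu+2\Sigma/p.$$

For $j\ge1$, the set $\{W\ge j\}$ is empty, or all of $\mathbb Z/p$, or the image of an interval $[-q(s-1),qs-1]$ with $q(2s-1)<p$. Multiplying its indicator function by $(1-x)(1-\mu)$ gives $0$ in the first two cases and $\mu T_s(\mu)$ in the third. Hence $\delta=-\frac12\sum_i d(Y,i)x^i$ satisfies
$$(1-x)(1-\mu)\,\delta=\mu P(\mu)-\Sigma/p$$
for some $(p,q)$-small $P$.

The homeomorphism (2) acts affinely on Spin$^c$ structures. So there are a generator $x'$ of $\langle x\rangle$, an element $\xi\in\langle x\rangle$ and a $(p,q')$-small $P'$ with
$$(1-x')(1-\mu')\,\delta=\xi P'(\mu')-\Sigma/p,\qquad \mu'=x'^{\,q'}.$$

Write $x'=\mu^\ell$ and $x=\mu'^{\,\ell'}$ with $0<\ell,\ell'<p$. Computing $(1-x)(1-x')\delta$ in two ways gives
$$\mu P(\mu)\sum_{i=0}^{\ell-1}\mu^i-\frac{\ell}{p}\Sigma=\xi P'(\mu')\sum_{i=0}^{\ell'-1}\mu'^{\,i}-\frac{\ell'}{p}\Sigma .$$
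Integrality forces $\ell=\ell'$. Then $\ell^2qq'\equiv1\pmod p$, and (4) holds. ∎

Sections 4–6 prove the following purely arithmetic statement.

**Theorem 6.** *Let $q>q'\ge5$, and let $(p,\ell)$ be admissible. Then $G(p)\le1$, unless $(p,q,q')=(17,6,5)$, in which case $G(p)=2$.*

## 4. Configurations and a duality

Define $n$ by
$$pn=\ell^2qq'-1,$$
and put $L=(\ell^2-1)/24$. Since $n\equiv-p^{-1}\pmod q$, we have $S(p,q)+S(n,q)=0$. Reciprocity then gives
$$S(q,p)+S(q,n)=(q+\ell^2q')\Bigl(\frac1p+\frac1n\Bigr)-6.$$
Subtracting the corresponding formula for $q'$ yields
$$\frac{G(p)+L}{p}+\frac{G(n)+L}{n}=0. \tag{5}$$

Let $\Lambda$ be the set of $(y,m,y',m')\in\bigl(\mathbb Z+\frac{\ell+1}2\bigr)^4$ satisfying
$$y'=\ell qy-pm,\qquad y=\ell q'y'-pm'. \tag{6}$$
These equations are equivalent to
$$m'=ny-\ell q'm,\qquad m=ny'-\ell qm'. \tag{7}$$

A *$(p,\ell)$-configuration* is an even, finitely supported weight function $\Lambda\to\mathbb Z$ with two properties.

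**(C1)** For each of the four coordinates, each class mod $\ell$ has total weight 1.

**(C2)** On the support,
$$2|y|<\ell+\frac pq,\quad 2|y'|<\ell+\frac p{q'},\quad 2|m'|<\ell+\frac nq,\quad 2|m|<\ell+\frac n{q'} .$$

By (7), the map $(y,m,y',m')\mapsto(m',y',-m,-y)$ turns a $(p,\ell)$-configuration into an $(n,\ell)$-configuration. We call this *duality*.

**Lemma 7.** *If a $(p,\ell)$-configuration exists, then $(p,\ell)$ is admissible. The converse holds when $\ell\le p/2$.*

*Proof.* Put $[\ell]=t^{-(\ell-1)/2}+\dots+t^{(\ell-1)/2}$. Given a configuration, (C1) and (C2) show that the weighted sums of $t^y$ and $t^{y'}$ equal $[\ell]P$ and $[\ell]P'$ with $P,P'$ small. The quantity $y-\ell q'y'$ is constant mod $p$ on $\Lambda$, which gives (4).

Conversely, choose a solution of (4) for which the top degree $g$ of $P$ is minimal. Let $g'$ be the top degree of $P'$. Write $[\ell]P=\sum E_yt^y$ and $[\ell]P'=\sum E'_{y'}t^{y'}$. On the supports,
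$$2|y|\le\ell+\frac{p-1}q<p,\qquad 2|y'|\le\ell+\frac{p-1}{q'}<p. \tag{8}$$
So (4) pairs the two supports bijectively. Paired values satisfy $E_y=E'_{y'}$ and $y-\ell q'y'\equiv\gamma\pmod p$, for a fixed $\gamma\in\mathbb Z+\frac{\ell+1}2$.

Both $E$ and $E'$ are even. Hence $E$, viewed mod $p$, is invariant under translation by $2\gamma$. The order of this translation divides both $p$ and the total weight $\ell$, so $2\gamma\equiv0\pmod p$. Therefore the pairing commutes with negation.

If $\ell$ is even, then $\gamma\notin\mathbb Z$, so $\gamma\equiv p/2$. If $\ell$ is odd, then $E_0$ is odd, so $0$ is paired with $0$ and $\gamma\equiv0$. In both cases (6) and (7) extend each pair $(y,y')$ to a point of $\Lambda$. Give this point weight $E_y$. Property (C1) holds for $y$ and $y'$, and hence for $m'$ and $m$ by (7).

It remains to bound $m$ and $m'$. From (6) and (8),
$$2|m|\le\ell+\frac{n+1}{q'},\qquad 2|m'|\le\ell+\frac{n+1}q .$$
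Neither $q$ nor $q'$ divides $n$, so (C2) can fail only if one of these is an equality. In that case $q(2g-1)=q'(2g'-1)=p-1$, and $y=g+\frac{\ell-1}2$ is paired with $y'=-g'-\frac{\ell-1}2$. Now
$$[\ell]T_g=t^y(1-t^{-\ell})(1-t^{1-2g}),\qquad [\ell]T_{g'}=t^{y'}(1-t^\ell)(1-t^{2g'-1}).$$
At $t=\mu$ and $t=\mu'$ respectively, both products of binomials equal $(1-x)(1-x'^{-1})$. So $P-E_yT_g$ and $P'-E_yT_{g'}$ also satisfy (4). This contradicts the minimality of $g$. ∎

## 5. Reduced configurations are collinear

Call a configuration *reduced* if $2\le\ell<p/2$ and $p\le n$. Fix one, and let $X=-X$ be its set of points of positive weight.

Since $p\le n$, we have $p<\ell q$, so $|y|<\ell$ on the support. A support point is determined by $y$, because $2|y'|<p$. Each class of $y$ mod $\ell$ therefore contains at most two support points, and exactly one point of $X$. Thus $|X|=\ell$. By (C1),

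$$\text{each coordinate takes every class mod }\ell\text{ exactly once on }X. \tag{9}$$

**Proposition 8.** *$X$ lies on a line through the origin.*

This is clear for $\ell\le3$, so assume $\ell\ge4$. Put $\rho=\ell q/p$ and $\theta=\ell/p+1/q'$. Then
$$\theta<0.7,\qquad \theta<(\rho+1)/5,\qquad |\rho y-m|=|y'|/p<\theta/2\ \text{ on }X .$$

Interchanging primed and unprimed letters gives a second *side*, with parameters $\rho',\theta'$. The following notation and Lemma 9 apply to either side, provided that its $\rho$ exceeds 1. They use only that $q,q'$ are distinct and at least 5.

Name the points of $X$ by their $y$-coordinates. For $y\in\mathbb Z+\frac{\ell+1}2$ with $0<y<\ell$, exactly one of $y$ and $\ell-y$ lies in $X$. The *central run* is the longest set of consecutive values $|y|\le(c-1)/2$ contained in $X$. Here $c\equiv\ell\pmod2$, and $c=0$ is allowed.

Put $a=\ell-c-1$, an odd integer. The largest point of $X$ is $y_{\max}=(\ell+a)/2$, so (C2) gives
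$$qa<p,\qquad \rho a<\ell,\qquad (\rho-1)a<c+1. \tag{10}$$

Let $\kappa$ be the integer nearest to $\rho$ if $\ell$ is odd, and the odd integer nearest to $\rho$ if $\ell$ is even. Write $\rho=\kappa+\sigma\omega$ with $\sigma=\pm1$ and $\omega>0$. Put $w=\omega p\in\mathbb Z$. On $X$,
$$m=\kappa y+\sigma j,\qquad j\in\mathbb Z,\qquad |\omega y-j|=|y'|/p<\theta/2 .$$
The function $j(y)$ is odd and nondecreasing.

Call the side *straight* if $\rho>1$ and $j=0$ on the central run. In that case
$$(c-1)\omega<\theta. \tag{11}$$

**Lemma 9.** *If a side is straight, then $X$ is collinear.*

*Proof.* If $j$ vanishes identically we are done. So assume $j(y_{\max})\ge1$, and hence $a\ge1$.

**Case 1: $a=1$.** Write $R=\max_X2|y'|=\ell+a'$. Then $a'$ is odd and $q'a'<p$. The points $(\ell-3)/2$ and $y_{\max}=(\ell+1)/2$ have distinct values of $2|y'|$. These values are $(\ell-3)w$ and $|z|$, where
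$$2p\,j(y_{\max})=(\ell+1)w+z. \tag{12}$$
Hence $p<R(\ell-1)/(\ell-3)$.

Suppose $\ell\ge5$. Since $R<0.7p$, we get $\ell\le7$. Since $p\ge5a'+1$, we then get $a'\le1$. As $p>2\ell$, this leaves $(\ell,p,R)=(5,11,6)$. By (9), $\{2w,|z|\}=\{2,6\}$. The right side of (12) is then at most 20, a contradiction.

Suppose $\ell=4$. Then $p\ge9$ is odd and $5(R-4)<p<3R$, so $R\le9$. By (9), one of $w,|z|$ lies in $\{1,7,9\}$ and the other in $\{3,5\}$. Equation (12) leaves only $(R,w,p)=(5,5,13)$ and $(7,7,19)$. We also have $4q\equiv\sigma w$ and $4q'w\equiv\sigma\pmod p$. In the first case $q,q'<13$, and one of them is $2$ mod $13$. In the second case $q'\le6$ and $q'\equiv\pm2\pmod{19}$. Both contradict $q,q'\ge5$.

**Case 2: $a\ge3$ and $\kappa=1$.** Here $m=y+j$, $\omega a<c+1$ and $\theta<(2+\omega)/5$. If $\omega>1/2$, then $\ell$ is even and $\omega>\theta$. This gives $c=0$ and $a<2$, which is excluded. So $\omega\le1/2$ and $\theta<1/2$. In particular, $j$ takes the same value at points of $X$ that differ by 1.

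We have $m(y_{\max})=\ell-\frac{c+1}2+j(y_{\max})$. This must avoid the classes of the central run, so $j(y_{\max})\ge c+1$. On the other hand,
$$j(y_{\max})<\omega a+\tfrac12\bigl(\omega(c+1)+\theta\bigr)<c+2 .$$
So $j(y_{\max})=c+1$ and $m(y_{\max})=\ell+\frac{c+1}2$.

Let $y_2$ be the second largest point. Since $a\ge3$, we have $y_2\ge(\ell-1)/2$. Put $j_2=j(y_2)$. If $j_2=0$, then $\omega(\ell-1)<\theta$ and $j(y_{\max})<\omega\ell+\theta/2<1$. So $j_2\ge1$.

The values strictly between $y_2$ and $y_{\max}$ are absent from $X$. Therefore
$$J=\{\tfrac{c+3}2,\dots,\ell-y_2-1\}\subset X,\qquad \ell-y_2\notin X.$$
Write $m(y_2)=\ell-z$. Since $m(y_2)<m(y_{\max})$, (9) gives $z\ge\frac{c+3}2$, so $z\in J$. Comparing $y_2$ with the point $-z$ in (9) shows that $j(z)\ne0$.

Thus $j\ge1$ on $J$, and $\omega(c+3)>2-\theta>3/2$. Together with (11), this forces $c\in\{1,2\}$, $\omega>0.3$, and $j=1$ on $J$.

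Now $2\omega>\theta$, so points with equal $j$ differ by at most 1. Hence $|J|\le2$. Since $m(\frac{c+3}2)=\frac{c+5}2$, (9) forces $z=\frac{c+3}2$. It follows that $j_2=|J|$ and $y_{\max}-y_2=j_2+1$. Therefore
$$\bigl|(j_2+1)\omega-(c+1-j_2)\bigr|<\theta,$$
which forces $j_2=c$.

If $c=1$, then $J=\{2\}$ and $3\notin X$, so $y_2=2$ and $\ell=5$. The positive points are $(y,m)=(2,3)$ and $(4,6)$, so $X$ is collinear.

If $c=2$, then $J=\{\frac52,\frac72\}$ and $y_2=\ell-\frac92>\frac72$. Also $\omega y_2<\frac94$, so $y_2<\frac{15}2$. Thus $\ell=10$ and $a=7$. The points $\frac72$ and $\frac{17}2$ give
$$\max(7w-2p,\ 6p-17w)<10+p/q'.$$
The integers $w=10q-p$ and $p$ are odd and coprime, so $|3w-p|\ge2$. The maximum is therefore at least $(p+14)/3$. Hence $p<40$ if $q'=5$, and $p<32$ if $q'\ge6$. Both contradict $p>7q$.

**Case 3: $a\ge3$ and $\kappa\ge2$.** Here $\rho>3/2$, and $\rho>2$ if $\ell$ is even.

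If $c\le2$, then (10) gives $c=1$, $a=3$, $\ell=5$ and $\rho<5/3$. The point $3$ would have $m=5$, contrary to (9). So the positive points are $2$ and $4$, with $m(2)=3$ and $m(4)\in\{6,7\}$. By (9), $m(4)=6$, and $X$ is collinear.

Assume $c\ge3$, so that $\ell\ge7$. By (10) and (11),
$$\omega<\theta/2,\qquad \omega(c+2)<5\theta/2,\qquad \omega a<2\theta/(\rho-1).$$
If $\rho<2$, then $\theta<0.6$ and $\rho>1.7$. So for every value of $\rho$,
$$\omega a<2,\qquad \omega(\ell+1)+\theta<4. \tag{13}$$

Also $\gcd(\kappa,\ell)=1$. Otherwise this gcd, being odd, is at least 3. Then $c\le\ell/3$ by (9), and $a<\ell/2.65$ by (10). This contradicts $\ell=a+c+1\ge7$.

Let $y_1=(\ell+b)/2$ be the smallest point with $j\ge1$. Suppose $b\ge3$. Then one of $(\ell\pm1)/2$ is a point with $j=0$, so $\omega(\ell-1)<\theta$. Since $\omega(\ell+a)>2-\theta$, we get
$$2(\ell-1)<\theta(2\ell-1)+\theta a<0.7(2\ell-1)+\ell/3,$$
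which is false for $\ell\ge7$. So $b\le1$, and $j(y_1)=1$ by (13). Also $y_1>(c+1)/2$, so $b>-a$. Hence $|b|\le a-2$.

Consider the point of $X$ congruent to $y_1+h$, where $\kappa h\equiv\sigma\pmod\ell$. If it had $j=0$, its $m$-coordinate would be congruent to $m(y_1)$. So it lies outside the central run, and is congruent to $(\ell+\tilde b)/2$ for some $|\tilde b|\le a$. We may therefore take $|h|\le a-1$. Since $\kappa\geq2$,
$$\kappa(a-1)\ge\ell-1>\rho a-1 .$$
Thus $\sigma=-1$ and $\omega a>\kappa-1$. By (13), $\kappa=2$. So $c$ is odd and $a\ge c+2$.

Now (10) gives $\omega>1/(c+2)$. Inequality (11) and $\theta<(3-\omega)/5$ give $\omega<3/(5c-4)$. Hence $c=3$, $\frac15<\omega<\frac3{11}$, $a=5$ and $\ell=9$. One of $4,5$ lies in $X$, with $m=7$ or $m=9$ respectively. These values are congruent to $m(-1)$ and $m(0)$, contrary to (9). ∎

**Lemma 10.** *Some side is straight.*

*Proof.* Recall that $q>q'$ and $\rho>1$.

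On a side with $\rho>1$ that is not straight, $j$ jumps inside the central run, so $\omega>1-\theta$. The first positive point of the run has $j=0$. So $\omega<\theta/2$ if $\ell$ is odd, and $\omega<\theta$ if $\ell$ is even. Thus $\theta>2/3$ or $\theta>1/2$, respectively.

Suppose neither side is straight. Then $\ell/p>0.3$, so $\rho'>1$. Since $\theta'=\ell/p+1/q<2/3$, the integer $\ell$ is even. Hence $c'\ge4$, $\frac13<\omega'<\frac23$, and $p,w,w'$ are odd.

Put $e=2w'-p$. If $|e|=1$, then $2\ell q'\equiv\pm1\pmod p$, so $w\equiv\pm2\pmod p$. This forces $w=p-2$, contradicting $\omega<0.7$. So $|e|\ge3$.

In the primed central run, $j'$ increases by 1 whenever $y'$ increases by 2. So the points of that run with $y'\equiv\frac12\pmod2$ satisfy $|y|=|p/4+ey'/2|$. Such points occur with either sign of $y'$ and with $|y'|\ge(c'-3)/2$. Hence $p+3(c'-3)\le2(\ell+a)$. As $c'=\ell-a'-1\ge4$, this gives
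$$p+3\le2\ell+2a,\qquad p+\ell\le2a+3a'+12. \tag{14}$$
Therefore $3p\le6a+6a'+21\le\frac{11}5(p-1)+21$, and $p\le23$.

The first inequality in (14) gives $a\ge3$. So $a=3$, $a'\le3$, $p\ge19$ and $\ell\ge8$. The second inequality then gives $(p,\ell)=(19,8)$. Hence $(q,q')=(6,5)$ and $\omega'=17/19$, a contradiction. ∎

Lemmas 9 and 10 prove Proposition 8.

## 6. Evaluating $G$, and the descent

Call $p$ *good* if it satisfies the conclusion of Theorem 6.

**Proposition 11.** *If a reduced $(p,\ell)$-configuration exists, then $p$ and $n$ are both good.*

*Proof.* By (5), it suffices to show that $-L\le G(p)\le1$. We do this in all cases except two, which we check directly.

By Proposition 8, $X$ consists of multiples of an integer solution $(e,f,\varepsilon e',\varepsilon f')$ of (6). We take $e,e'>0$, $\varepsilon=\pm1$ and $\gcd(e,f)=\gcd(e',f')=1$. Then
$$pf=\ell qe-\varepsilon e',\qquad pf'=\ell q'e'-\varepsilon e. \tag{15}$$
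The $\ell$ multipliers differ by integers. So $e,f,e',f'$ are coprime to $\ell$ by (9), and (C2) gives
$$\ell e-\ell-e<p/q<\ell,\qquad \ell e'-\ell-e'<p/q'. \tag{16}$$

If $e\ge2$, then (16) gives $e=2$ or $(\ell,e)=(2,3)$. Moreover,
$$1<\rho<\frac{\ell}{\ell e-\ell-e},\qquad |\rho e-f|=\frac{e'}p<\frac{0.7}{\ell-1}.$$
Together with coprimality, these inequalities leave
$$(\ell,e,f)\in\{(3,2,5),\ (5,2,3),\ (2,3,5)\}. \tag{17}$$

In all cases $e\le3<q'$, so $f'>0$. If $e'\ge2$, then (15) and (16) give $f'(\ell e'-\ell-e')\le\ell e'$. That is, $1/\ell+1/e'+1/f'\ge1$. So either $f'=1$ or $\{\ell,e',f'\}=\{2,3,5\}$.

We use the following form of (1). If $A,B>0$ are coprime, $p\gamma\equiv-\varepsilon\pmod{AB}$, and $Bz\equiv\varepsilon A\pmod p$, then
$$S(z,p)=\varepsilon\Bigl(\frac{p^2+A^2+B^2}{pAB}-3\Bigr)+S(\gamma A,B)+S(\gamma B,A). \tag{18}$$

**Case $e=e'=1$.** Then $q\equiv q'\pmod p$, so $G(p)=0$.

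**Case $e,e'\ge2$.** By (15) and (17), $e'f'\equiv ef\equiv1\pmod\ell$. If $f'=1$, then $e'\ge\ell+1$, so $p>\ell^2q'$. Since also $p>q$, this contradicts $p\le n$. If $(e',f')=(e,f)$, then $q=q'$, which is excluded.

So $(e',f')=(f,e)$. Then (15) says that $p+\varepsilon=30h$, $q=f^2h$ and $q'=e^2h$ for an integer $h$. Apply (18) with $\gamma=1$ and $(A,B)=(f,\ell e)$ and $(e,\ell f)$. This gives $G(p)=-L$.

**Case where exactly one of $e,e'$ equals 1.** Put
$$(\beta,\gamma,u,v)=\begin{cases}(e',f',q',q)&\text{if }e=1,\\ (e,f,q,q')&\text{if }e'=1.\end{cases}$$
Then $p\gamma=\ell\beta u-\varepsilon$ and $\ell v\equiv\varepsilon\beta\pmod p$, so $v\equiv\beta^2u\pmod p$. Let $M=(\ell^2-1)(\beta^2-1)$. Applying (18) with $(A,B)=(\beta,\ell)$ and $(1,\ell\beta)$ gives
$$S(v,p)-S(u,p)=-\frac{Mu}p+\Bigl[\frac{M\gamma}{\ell\beta}+S(\gamma\beta,\ell)+S(\gamma\ell,\beta)-S(\gamma,\ell\beta)\Bigr].$$

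If $\gamma=1$, the bracket vanishes by reciprocity. Write $v=\beta^2u+ip$. Then $n=p+2\varepsilon+i\ell^2u$, and $n\ge p$ forces $i\ge0$. So $G(p)=-Mu/(24(v-u))$ lies in $[-L,0)$.

Otherwise $\{\ell,\beta,\gamma\}=\{2,3,5\}$. For $\gamma=5,3,2$ the bracket equals $20+4$, $\frac{108}5+\frac{12}5$ and $\frac{128}5-\frac85$, respectively. Each of these is 24, so
$$G(p)=\frac{p-Mu/24}{v-u}.$$
The table lists the solutions of $p\gamma=\ell\beta u-\varepsilon$. Here $h$ is a positive integer, and $v_0$ is the least positive residue of $\beta^2u$ mod $p$. In the last four rows $h\ge2$, because $u\ge5$.

| $(\ell,\beta,\gamma)$ | $p$ | $u$ | $p-Mu/24$ | $v_0$ | $G(p)$ when $v=v_0$ |
|---|---|---|---|---|---|
| $(2,3,5)$ | $6h+\varepsilon$ | $5h+\varepsilon$ | $h$ | $3h+2\varepsilon$ | $-h/(2h-\varepsilon)$ |
| $(3,2,5)$ | $6h+\varepsilon$ | $5h+\varepsilon$ | $h$ | $2h+\varepsilon$ | $-L$ |
| $(2,5,3)$ | $10h+3\varepsilon$ | $3h+\varepsilon$ | $h$ | $5h+4\varepsilon$ | $h/(2h+3\varepsilon)$ |
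| $(5,2,3)$ | $10h+3\varepsilon$ | $3h+\varepsilon$ | $h$ | $2h+\varepsilon$ | $-L$ |
| $(3,5,2)$ | $15h-8\varepsilon$ | $2h-\varepsilon$ | $-h$ | $5h-\varepsilon$ | $-L$ |
| $(5,3,2)$ | $15h-8\varepsilon$ | $2h-\varepsilon$ | $-h$ | $3h-\varepsilon$ | $-L$ |

If $v\ge v_0+p$, then $0<G(p)<1$ in rows 1–4, and $-L<G(p)<0$ in rows 5–6. This leaves rows 1 and 3 with $v=v_0$.

In row 3, $G(p)>0$, so $G(n)<0$. Also $G(p)\le1$ unless $(h,\varepsilon)=(2,-1)$. In that case $(p,q,q')=(17,6,5)$ and $G(p)=2$.

In row 1, $G(p)<0$ and $n=10h+7\varepsilon$. By (5), $G(n)=(h+\varepsilon)/(2h-\varepsilon)$. This is at most 1 unless $h=\varepsilon=1$. In that case $(n,q,q')=(17,6,5)$ and $G(n)=2$. ∎

*Proof of Theorem 6.* We use induction on $p$. If $\ell\equiv\pm1\pmod p$, which includes the case $p=1$, then $qq'\equiv1\pmod p$ and $G(p)=0$. Otherwise we may take $2\le\ell<p/2$.

By Lemma 7 and duality, there are configurations for both $(p,\ell)$ and $(n,\ell)$. If $n>2\ell$, one of the two is reduced, and Proposition 11 applies. Since $n$ is coprime to $\ell$, we may assume $n<2\ell$.

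If $\ell\equiv\pm1\pmod n$, then $G(n)=0$, and $G(p)<0$ by (5). Otherwise choose $\ell_1\equiv\pm\ell\pmod n$ with $2\le\ell_1<n/2$. Then $\ell\ge n-\ell_1$, and $(n,\ell_1)$ is admissible. Put
$$n_1=(\ell_1^2qq'-1)/n<p.$$
By Lemma 7 and duality, $(n_1,\ell_1)$ is admissible. So $n_1$ is good by induction.

The function $(z^2-1)/(z^2qq'-1)$ increases for $z\ge1$, so $(\ell^2-1)/p\ge(\ell_1^2-1)/n_1$. Subtracting the instances of (5) for $(p,n)$ and $(n_1,n)$ therefore gives
$$\frac{24G(p)}p\le\frac{24G(n_1)}{n_1}-\frac{\ell^2-\ell_1^2}{n}\le\frac{24G(n_1)}{n_1}-(n-2\ell_1).$$
Since $n\ge2\ell_1+1$ and $qq'\ge30$,
$$n_1(n-2\ell_1)\ge\frac{nn_1}{2\ell_1+1}\ge\frac{30\ell_1^2-1}{2\ell_1+1}>23 .$$
The left side is an integer, so it is at least 24. Hence $G(n_1)\le1$ implies $G(p)\le0$.

In the exceptional case, $n_1=17$ and $n=(30\ell_1^2-1)/17$. Then $n-2\ell_1\ge3>48/17$, and again $G(p)\le0$. ∎

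## 7. Proofs of the main results

*Proof of Theorem 1.* Suppose (2) holds. By Proposition 4, $q'\ge5$. By Proposition 5, some $(p,\ell)$ is admissible. By Proposition 3, $G(p)\ge N\ge2$. Theorem 6 then forces $(p,q,q')=(17,6,5)$ and $G(p)=2$. But now $k=1$, so $N=\min(17,6\hat\nu)\ge6$. This contradicts $N\le G(p)$. ∎

*Proof of Corollary 2.* (a) Comparing first homology shows that neither slope is zero. If the homeomorphism preserves orientation, then $r'=-r$ by [NW, Theorem 1.2]. If it reverses orientation and $rr'<0$, then $r'=-r$ by Theorem 1. Whenever $r'=-r$, (F1) gives $\hat\nu=0$, so $\tau(K)=0$. If $rr'>0$, the surgeries are L-spaces by [OS2, Theorem 9.8].

(b) The only nontrivial alternating knots with a rational L-space surgery are the $T(2,n)$ [OS4, Theorem 1.5]. The signature of an alternating knot equals $-2\tau$ [OS3]. Now apply (a). ∎

## References

- [BL] S. Boyer, D. Lines, *Surgery formulae for Casson's invariant and extensions to homology lens spaces*, J. Reine Angew. Math. 405 (1990).
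- [FPS] D. Futer, J. Purcell, S. Schleimer, *Excluding cosmetic surgeries on hyperbolic 3-manifolds*, arXiv:2403.10448.
- [I1] T. Ito, *Special alternating knots with sufficiently many twist regions have no chirally cosmetic surgeries*, arXiv:2301.09855.
- [I2] T. Ito, *A non-torus positive 2-bridge knot does not admit chirally cosmetic surgeries*, arXiv:2311.02829.
- [IIS1] K. Ichihara, T. Ito, T. Saito, *Chirally cosmetic surgeries and Casson invariants*, arXiv:1707.00152.
- [IIS2] K. Ichihara, T. Ito, T. Saito, *On constraints for knots to admit chirally cosmetic surgeries and their calculations*, Pacific J. Math. 321 (2022), 167–191; arXiv:2112.04156.
- [IJ] K. Ichihara, I. D. Jong, *Large alternating Montesinos knots do not admit purely cosmetic surgeries*, arXiv:2401.07269.
- [NW] Y. Ni, Z. Wu, *Cosmetic surgeries on knots in $S^3$*, J. Reine Angew. Math. 706 (2015); arXiv:1009.4720.
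- [OS1] P. Ozsváth, Z. Szabó, *Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary*, Adv. Math. 173 (2003).
- [OS2] P. Ozsváth, Z. Szabó, *Knot Floer homology and rational surgeries*, Algebr. Geom. Topol. 11 (2011).
- [OS3] P. Ozsváth, Z. Szabó, *Heegaard Floer homology and alternating knots*, Geom. Topol. 7 (2003).
- [OS4] P. Ozsváth, Z. Szabó, *On knot Floer homology and lens space surgeries*, Topology 44 (2005).
- [Ra] H. Rademacher, *Generalization of the reciprocity formula for Dedekind sums*, Duke Math. J. 21 (1954).
- [Ren] Q. Ren, *Families of cosmetic surgeries*, arXiv:2604.02672.
- [V] K. Varvarezos, *Heegaard Floer homology and chirally cosmetic surgeries*, arXiv:2112.03144.
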